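# The Effect of the Entry Distribution on Large Deviations of the Spectral Radius of Non-Hermitian Random Matrices

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the exponential rate of the probability that a large matrix with independent, identically distributed (i.i.d.) entries has an eigenvalue near a given point outside the unit disk. This rate governs the upper tail of the spectral radius and the probability that a randomly coupled linear system is unstable. Both problems reduce to finding a vector that almost annihilates a random quadratic form.

Our main result is a large deviation principle with a variational rate function. It holds for every bounded entry distribution, real or complex, and for a class of unbounded ones that includes Gaussian and sparse Gaussian entries. For real entries, and for complex entries with $\mathrm E\xi^2=0$, the rate equals the Gaussian rate on an explicit interval next to the unit circle. It does so at every radius if and only if the moment generating function of the entries is dominated by the Gaussian one. In particular, a normalized random sign matrix has spectral radius at least $r>1$ with probability $\exp(-\frac n2(r^2-1-2\log r)+o(n))$.

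## I. Introduction

In May's model of a complex system [2], $n$ units interact through a matrix $X$ of i.i.d. centered entries with variance $1/n$, and each unit is damped at rate $r$. The spectral radius $\rho(X)$ tends to one [3], [4], so the system is typically stable when $r>1$. The fluctuations of $\rho(X)$ are also understood in considerable generality [5]. Instability at a fixed $r>1$ is an exponentially rare event, and these results do not give its probability. For Gaussian entries the exponent follows from exact formulas for the eigenvalues [6], [7]. Such formulas are not available for other entries, such as random signs.

This paper computes the exponent for a general entry distribution. To our knowledge, no earlier result does so for all bounded distributions, or identifies the rate where it is not Gaussian. The closest work concerns Hermitian matrices. Guionnet and Husson [8] treated the largest eigenvalue for entries with a Gaussian-dominated moment generating function. Augeri, Guionnet and Husson [9] and Cook, Ducatez and Guionnet [10] went on to more general sub-Gaussian entries. Those arguments use the fact that the largest eigenvalue is the maximum of a quadratic form. The spectral radius has no such description, and a small perturbation can change it drastically.

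Our starting point is the analysis of finite rate feedback by Dai, Liu and Rider [1]. To measure how many vectors match a random quadratic form, they freeze its spectrum and reduce the question to a large deviation of a weighted sum of exponential variables. Beyond a threshold, their optimal tilt sticks to an endpoint set by the extreme eigenvalue [1, Proposition 5]. (The same transition occurs for rank one spherical integrals [11].) We use this regime as a detector. For the form $|(z-X)y|^2$, the volume of matching vectors reveals whether $z-X$ is nearly singular. Averaged over $X$, the same volume factorizes over rows and can be computed. A coupling argument then shows that near singularity is accompanied by a true eigenvalue, outside an event of negligible probability.

Several other ideas are borrowed. The comparison of a conditional integral with its average comes from [8]. The three scales of coordinates in our formula, and the form of our hypothesis, have Hermitian precedents in [9], [10]. The sequential coupling is Marton's [14], and the determinant that locates outliers is used as in Tao [12].

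Section II sets up the problem, and Section III collects the random matrix facts we need. Section IV states Theorem 1 and derives it from a conditional estimate (Theorem 2), an averaged estimate (Theorem 3) and a stability result (Theorem 4). Examples follow in Section V. The supporting estimates are proved in the appendices.

*Remark 1.* We treat deviations outside the unit disk only. The event $\rho(X)\le r<1$, whose Gaussian probability decays at speed $n^2$, is not considered.

## II. System Model

### A. The Ensemble

Let $\xi$ be a complex (possibly real) random variable with law $\mu$, $\mathrm E\xi=0$ and $\mathrm E|\xi|^2=1$. Let $X=n^{-1/2}(\xi_{ab})_{a,b\le n}$, where the $\xi_{ab}$ are independent copies of $\xi$. For $t\in\mathbb C\cong\mathbb R^2$ put
$$\Lambda(t)=\log \mathrm E\,e^{\mathrm{Re}(t\xi)},\qquad \Lambda_0(t)=\tfrac12\mathrm E\,(\mathrm{Re}(t\xi))^2 .$$
We assume throughout:

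**(H)** $\Lambda$ is finite with bounded Hessian, and $\Lambda_\infty(t)=\lim_{u\to\infty}u^{-2}\Lambda(ut)$ exists for every $t$.

Every bounded $\xi$ satisfies (H), with $\Lambda_\infty=0$. So do Gaussian variables and their products with independent Bernoulli variables.

Under (H) we have $0\le\Lambda(t)\le C|t|^2$, $|\nabla\Lambda(t)|\le C|t|$, and $\mathrm Ee^{c|\xi|^2}<\infty$ for some $c>0$. By equicontinuity,
$$u^{-2}\Lambda(ut)\to\Lambda_0(t)\quad(u\downarrow0),\qquad u^{-2}\Lambda(ut)\to\Lambda_\infty(t)\quad(u\uparrow\infty)\tag{1}$$
uniformly on bounded sets. Both limits are positively homogeneous of degree two.

Let $\sigma\ge1$ be the least constant with $\Lambda\le\sigma^2\Lambda_0$. It is finite, because $\Lambda$ is constant along any direction in which $\Lambda_0$ vanishes. Set $\beta=2$ if $\mathrm E\xi^2=0$, and $\beta=1$ otherwise.

### B. Unified Formulation

The event $\rho(X)\ge r$ says that the spectrum meets $\{|z|\ge r\}$. The system $\dot x=(X-r)x$ fails to be asymptotically stable exactly when the spectrum meets $\{\mathrm{Re}\,z\ge r\}$. We therefore study
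$$P_n(z,\eta)=\Pr\big(X\text{ has an eigenvalue }\lambda\text{ with }|\lambda-z|<\eta\big),\qquad |z|>1 .$$

We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_p$ for the $\ell^p$ norm of the singular values. Relative entropy is $D(\cdot\|\cdot)$, and $h$ is differential entropy on $\mathbb C$. The Legendre transform is $L^*(s)=\sup_{t\in\mathbb C}[\mathrm{Re}(ts)-L(t)]$. Logarithms are natural, and constants $C$ do not depend on $n$.

## III. Preliminaries

### A. Asymptotic Random Matrix Theory

**Proposition 1** ([3], [13]). *As $n\to\infty$:*

1. *For each fixed $\ell\ge1$, $\limsup\|X^\ell\|\le \ell+1$ almost surely.*
2. *The empirical eigenvalue distribution of $X$ converges weakly, almost surely, to the uniform law on the unit disk.*

Fix $z$ with $|z|>1$ and let $r_0=(1+|z|)/2$. Let $\mathcal G_n$ be the set of matrices $Y$ with
$$\|Y\|\le3,\qquad \sup_{|\zeta|\ge r_0}\|(\zeta-Y)^{-1}\|\le\kappa,\qquad \Big|\tfrac1n\log|\det(z-Y)|-\log|z|\Big|\le\gamma_n .$$
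We can choose $\kappa=\kappa(z)$ and $\gamma_n\to0$ so that $\Pr(X\in\mathcal G_n)\to1$. For the resolvent bound, take $\ell$ with $\ell+2<r_0^\ell$ and sum the Neumann series. For the determinant, integrate the function $\log|z-\lambda|$, which is bounded and harmonic on $|\lambda|\le r_0$, against the eigenvalue distribution.

### B. Regular Matrices

Call $X$ *$A$-regular* if $\|X-Y\|_4\le A$ for some $Y\in\mathcal G_n$. The following is proved in Appendix B.

**Proposition 2.** *For every $K$ there is an $A$ such that $\Pr(X\text{ is not }A\text{-regular})\le e^{-Kn}$ for all large $n$.*

Let $X$ be $A$-regular. Split the singular value decomposition of $X-Y$ at the level $1/(2\kappa)$, and add the small part to $Y$. This gives
$$X=Y'+B,\qquad \|B\|\le A,\qquad \mathrm{rank}\,B\le k:=\lceil(2\kappa A)^4\rceil,\qquad \sup_{|\zeta|\ge r_0}\|(\zeta-Y')^{-1}\|\le2\kappa .\tag{2}$$
Let $s_1\le\dots\le s_n$ denote the singular values of $z-X$. By (2), at most $k$ of them are below $1/(2\kappa)$.

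## IV. Main Results

A *profile* is a triple $\nu=(\nu_0,\nu_1,\nu_2)$ of measures on $\mathbb C$ such that:

- $\nu_0$ is a probability measure with finite second moment;
- $\nu_1$ is a finite measure with finite support in $\mathbb C\setminus\{0\}$;
- $\nu_2$ is a finite sum of unit point masses in $\mathbb C\setminus\{0\}$.

The last two may be zero. The *mass* of $\nu$ is $m(\nu)=\int|x|^2\,d(\nu_0+\nu_1+\nu_2)$. For $i=0,1,2$ define
$$L_i(t)=\frac{|t|^2}4+\sum_{j=0}^2\int\Lambda_{ij}(tx)\,d\nu_j(x),\qquad 
\Lambda_{ij}=\begin{cases}\Lambda_0,&i+j<2,\\ \Lambda,&i+j=2,\\ \Lambda_\infty,&i+j>2.\end{cases}$$
Then $L_0$ is the logarithmic moment generating function of a random variable $S_\nu$. It is the independent sum of a centered Gaussian variable and one copy of $w\xi$ for each point $w$ of $\nu_2$. Let $p_\nu$ be its density, and let $z\nu_0$ be the image of $\nu_0$ under multiplication by $z$. Define
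$$\mathcal I_z(\nu)=D(z\nu_0\,\|\,p_\nu)+\sum_{i=1}^2\int L_i^*(zx)\,d\nu_i(x),$$
$$I(z)=\lim_{R\to\infty}\ \inf_{m(\nu)\ge R}\mathcal I_z(\nu),\qquad J(r)=\inf_{|z|=r}I(z).$$

**Theorem 1.** *Assume (H).*

1. *For every $|z|>1$ we have $0<I(z)<\infty$, and*
$$\lim_{\eta\downarrow0}\liminf_{n\to\infty}\tfrac1n\log P_n(z,\eta)=\lim_{\eta\downarrow0}\limsup_{n\to\infty}\tfrac1n\log P_n(z,\eta)=-I(z).$$
2. *The function $J$ is lower semicontinuous, and $J(r)/r^2$ is positive and nondecreasing on $(1,\infty)$. For every $r>1$ and $\eta>0$,*
$$\limsup_{n\to\infty}\tfrac1n\log\Pr(\rho(X)\ge r)\le-J(r)\le\liminf_{n\to\infty}\tfrac1n\log\Pr(|\rho(X)-r|<\eta).$$

*Thus $\rho(X)$ satisfies the large deviation principle on $(1,\infty)$ with speed $n$ and rate $J$. In particular, $\frac1n\log\Pr(\rho(X)\ge r)\to-J(r)$ at each continuity point of $J$.*

*Remark 2.* A profile describes an approximate eigenvector $y$ with $|y|^2$ of order $n$. The measure $\nu_j$ records its coordinates of size $n^{j/4}$, of which there are about $n^{1-j/2}$. The three terms of $\mathcal I_z$ are the costs paid by the corresponding rows of $X$.

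The rate can often be evaluated in closed form. Put $\varphi(s)=s-1-\log s$ for $s\ge1$, and $\varphi(s)=0$ for $s<1$.

**Corollary 1.** *Suppose that $\xi$ is real $(\beta=1)$ or that $\mathrm E\xi^2=0$ $(\beta=2)$. Let $r>1$.*

1. *If $r^{-2}\ge1-\sigma^{-4}$, then $J(r)=I(r)=\frac\beta2(r^2-1-2\log r)$.*
2. *In general, $\frac\beta2\varphi(r^2/\sigma^2)\le J(r)\le\frac\beta2\min\{\varphi(r^2),\,r^2/\sigma^2\}$.*
3. *The identity $J(r)=\frac\beta2(r^2-1-2\log r)$ holds for all $r>1$ if and only if $\sigma=1$.*

We prove Theorem 1 by evaluating one integral in two ways. For $R>0$ let $\Omega_R=\{y\in\mathbb C^n:\ Rn<|y|^2<4Rn\}$, and define the *matching volume*
$$Z_R(X)=\frac{|z|^{2n}}{\pi^n}\int_{\Omega_R}e^{-|(z-X)y|^2}\,dy .$$
The first evaluation holds the matrix fixed.

**Theorem 2.** *Fix $A$ and $R\ge5\kappa^2$. Uniformly over $A$-regular $X$,*
$$e^{-nRs_1^2-o(n)}\le Z_R(X)\le e^{o(n)}\min\big\{1,\ 2^ne^{-nRs_1^2/2}\big\}.$$
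*For every $X$ we have $Z_R(X)\le(4eR|z|^2)^n$.*

The second evaluation averages over the matrix.

**Theorem 3.** *For every $R>0$,*
$$\limsup_{n\to\infty}\tfrac1n\log\mathrm EZ_R\le-\inf_{m(\nu)\ge R/2}\mathcal I_z(\nu).$$
*For every profile $\nu$ with $m(\nu)=2R$,*
$$\liminf_{n\to\infty}\tfrac1n\log\mathrm EZ_R\ge-\mathcal I_z(\nu).$$

These two results give the probability that $s_1$ is small. For an arbitrary matrix, a small $s_1$ does not imply a nearby eigenvalue. For a regular matrix it does.

**Theorem 4.** *For all $A,\eta>0$ there is an $\epsilon>0$, independent of $n$, such that every $A$-regular $X$ with $s_1\le\epsilon$ has an eigenvalue at distance less than $\eta$ from $z$.*

*Proof of Theorem 1.* Proposition 3 in Appendix A shows that $I$ is finite and positive.

*Part 1, upper bound.* An eigenvalue within $\eta$ of $z$ forces $s_1\le\eta$. By Proposition 2 and Theorem 2, for any $K$ and any $R\ge5\kappa^2$,
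$$P_n(z,\eta)\le e^{nR\eta^2+o(n)}\,\mathrm EZ_R+e^{-Kn}.$$
Apply Theorem 3. Then let $K\uparrow\infty$, $\eta\downarrow0$ and $R\uparrow\infty$, in this order.

*Part 1, lower bound.* Fix $\eta>0$ and $\gamma\in(0,1)$, and set $K=I(z)+2$. By Proposition 2 and Theorem 4, there is an $\epsilon>0$ with
$$P_n(z,\eta)\ge\Pr(s_1\le\epsilon)-e^{-Kn}\tag{3}$$
for large $n$. Choose a profile with $\mathcal I_z(\nu)\le I(z)+\gamma$ whose mass $2R$ is so large that $R\ge5\kappa^2$ and $R\epsilon^2/2-\log2\ge K$. Use Proposition 2 again, with $A$ so large that irregular matrices have probability at most $(4eR|z|^2)^{-n}e^{-Kn}$. Theorems 2 and 3 give
$$e^{-n(I(z)+\gamma)-o(n)}\le\mathrm EZ_R\le e^{o(n)}\big(\Pr(s_1\le\epsilon)+e^{-Kn}\big)+e^{-Kn}.$$
With (3), this yields $\liminf\frac1n\log P_n(z,\eta)\ge-I(z)-\gamma$. Let $\gamma\downarrow0$.

*Part 2.* We have $P_n(z,\eta)\ge P_n(z',\eta/2)$ whenever $|z'-z|<\eta/2$, so Part 1 makes $I$ lower semicontinuous. Hence the infimum defining $J$ is attained, and $J$ is positive and lower semicontinuous. Proposition 3(3) shows that $J(r)/r^2$ is nondecreasing. In particular, $J$ is strictly increasing.

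Outside an event of probability $e^{-Kn}$, we have $\rho(X)\le\|X\|\le A+3$. Cover the annulus $r\le|z|\le A+3$ by finitely many small disks, apply Part 1, and let $K\uparrow\infty$. This proves the first inequality. For the second, choose $|z|=r$ with $I(z)=J(r)$. Then
$$\Pr(|\rho(X)-r|<\eta)\ge P_n(z,\eta)-\Pr(\rho(X)\ge r+\eta),$$
and the subtracted term is negligible because $J(r+\eta)>J(r)$. ∎

### A. The Matching Volume for a Given Spectrum

We prove Theorem 2. Its last assertion follows from $\mathrm{vol}\,\Omega_R\le(4\pi Rn)^n/n!$.

Let $X$ be $A$-regular, with $Y\in\mathcal G_n$ as in the definition, and put $\delta=n^{-1/8}$. The function $\log(s^2+\delta^2)$ is $\delta^{-1}$-Lipschitz. By Mirsky's inequality, the ordered singular values of $z-X$ and $z-Y$ differ in $\ell^1$ by at most $\|X-Y\|_1\le An^{3/4}$. Those of $z-Y$ are at least $1/\kappa$. Therefore
$$\Big|\sum_a\log(s_a^2+\delta^2)-2n\log|z|\Big|\le An^{7/8}+n\kappa^2\delta^2+2n\gamma_n=o(n).$$

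Inserting the factor $e^{-\delta^2|y|^2}$ in the integral changes $Z_R$ by a factor $e^{o(n)}$. The integrand is then a multiple of a Gaussian density. In the basis of right singular vectors we obtain
$$Z_R(X)=e^{o(n)}\Pr\Big(Rn<\sum_{a=1}^n\frac{E_a}{s_a^2+\delta^2}<4Rn\Big),\tag{4}$$
where the $E_a$ are independent exponential variables of mean one and the $s_a$ are held fixed. This is the type of representation used in [1].

The event in (4) implies $\sum_aE_a\ge Rns_1^2$. Since $\mathrm Ee^{E_a/2}=2$, the Chernoff bound gives the upper estimate.

For the lower estimate, we let the first term carry the deviation. The other terms have total mean at most $kn^{1/4}+4\kappa^2n\le Rn$ for large $n$. Their sum is therefore at most $2Rn$ with probability at least $1/2$. Independently, the first term lies in $(Rn,2Rn)$ with probability $e^{-q}(1-e^{-q})$, where $q=Rn(s_1^2+\delta^2)\to\infty$. Since $q=Rns_1^2+o(n)$, the proof is complete. ∎

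### B. The Average Matching Volume

We prove Theorem 3. For $y\in\Omega_R$ put $v=y/\sqrt n$. Let $p_v$ be the density of $\sum_b\xi_bv_b+g$, where the $\xi_b$ are independent copies of $\xi$ and $g\sim\mathcal{CN}(0,1)$ is independent of them. Since the rows of $X$ are independent,
$$\mathrm EZ_R=|z|^{2n}\int_{\Omega_R}e^{-nF_n(y)}\,dy,\qquad F_n(y)=-\frac1n\sum_a\log p_v(zy_a)\ge0 .\tag{5}$$
The corresponding quantity for a profile is
$$F(\nu)=-\int\log p_\nu(zx)\,d\nu_0(x)+\sum_{i=1}^2\int L_i^*(zx)\,d\nu_i(x).$$
It is finite, and
$$\mathcal I_z(\nu)=F(\nu)-h(\nu_0)-2\log|z| ,\tag{6}$$
where $h(\nu_0)=-\infty$ is allowed.

Consider a sequence $y=y^{(n)}\in\Omega_R$, possibly along a subsequence of $n$. We call it *separated* if there are numbers $T=T_n\to\infty$ with $T\le n^{1/10}$, and disjoint index sets $N_0,N_1,N_2$, such that:

- (a) $|y_a|\le T$ on $N_0$, $\ T^2\le|y_a|\le\sqrt n/T^2$ on $N_1$, and $|y_a|\ge\sqrt n/T$ on $N_2$;
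- (b) the sum of $|y_a|^2$ over the remaining indices is $o(n)$;
- (c) $n^{-1}\sum_{a\in N_0}\delta_{y_a}$ converges weakly to a probability measure $\nu_0$, and the second moments converge too.

For such a sequence, set
$$\nu_j^{(n)}=n^{j/2-1}\sum_{a\in N_j}\delta_{n^{-j/4}y_a},\qquad \nu^{(n)}=(\nu_0,\nu_1^{(n)},\nu_2^{(n)}).$$
Then $m(\nu^{(n)})=|y|^2/n+o(1)$. The next lemma is proved in Appendix B.

**Lemma 1.** *Along a separated sequence, $F_n(y)-F(\nu^{(n)})\to0$.*

#### 1) Proof of the Upper Bound

Let $\Phi=\inf_{m(\nu)\ge R/2}\mathcal I_z(\nu)$, which is finite, and fix $\gamma>0$. Let $\mathcal P$ be the weakly compact set of probability measures on $\mathbb C$ with second moment at most $4R$. It contains the empirical measure $\hat y=n^{-1}\sum_a\delta_{y_a}$ of each $y\in\Omega_R$. By compactness, it suffices to find for each $\nu_0\in\mathcal P$ a neighborhood $U$ in $\mathcal P$ such that $\{\hat y\in U\}$ contributes at most $e^{-n(\Phi-2\gamma)}$ to (5) for large $n$.

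For any $c>h(\nu_0)$, every sufficiently small $U$ satisfies
$$\mathrm{vol}\{y\in\Omega_R:\hat y\in U\}\le e^{cn}\quad\text{for large }n.\tag{7}$$
This follows from Sanov's theorem [16] for the reference density $e^{-|x|}/2\pi$, since the integral of $|x|$ is a continuous function on $\mathcal P$.

If $h(\nu_0)=-\infty$, then (7) and $F_n\ge0$ suffice. Otherwise, it is enough to show that for some $U$ and all large $n$,
$$F_n(y)\ge\Phi+h(\nu_0)+2\log|z|-\gamma\quad\text{whenever }y\in\Omega_R,\ \hat y\in U.\tag{8}$$

Suppose that no $U$ works. Then (8) fails along a sequence with $\hat y\to\nu_0$. Pass to a subsequence on which, for each $\ell$, the $\ell$-th largest of the $|v_a|$ converges to a limit $w_\ell$. Note that $\sum_\ell w_\ell^2\le4R$. For fixed $T$,
$$\limsup_n\frac1n\sum_{|y_a|\le T}|y_a|^2\le\int|x|^2d\nu_0,\qquad 
\limsup_n\frac1n\sum_{T<|y_a|<T^2}|y_a|^2\le\int_{|x|\ge T}|x|^2d\nu_0,$$
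$$\limsup_n\sum_{T^{-2}<|v_a|<T^{-1}}|v_a|^2\le\sum_{\ell:\,w_\ell\le1/T}w_\ell^2 .$$
The last inequality holds because the sum on the left involves only the $4RT^4$ largest coordinates. The last two right-hand sides tend to zero as $T\to\infty$.

Let $T_n\to\infty$ slowly enough, and let $N_j$ consist of all indices that meet the corresponding condition in (a). The sequence is then separated, with limit $\nu_0$ in (c). Its profiles have mass at least $R-o(1)$. Lemma 1 and (6) now give (8) for large $n$, a contradiction.

#### 2) Proof of the Lower Bound

Let $m(\nu)=2R$. We may assume that $\mathcal I_z(\nu)<\infty$, so that $h(\nu_0)$ is finite. We restrict the integral (5) to the vectors built as follows.

- For each point $x$ of $\nu_2$, one coordinate ranges over the unit disk centered at $\sqrt n\,x$.
- For each atom $x$ of $\nu_1$, of weight $c$, a group of $\lfloor c\sqrt n\rfloor$ coordinates ranges over the unit disk centered at $n^{1/4}x$.
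- The other $n'=n-O(\sqrt n)$ coordinates range over a typical set for $\nu_0^{\otimes n'}$. On this set the empirical measure is within $o(1)$ of $\nu_0$ in the quadratic Wasserstein distance, and the product density is at most $e^{-nh(\nu_0)+o(n)}$.

By the law of large numbers, the typical set can be chosen with probability at least $1/2$. The resulting set of vectors thus has volume at least $e^{nh(\nu_0)-o(n)}$. It lies in $\Omega_R$ for large $n$, because $|y|^2/n\to2R$.

Any sequence of these vectors is separated. Take $T=\log n$, let $N_2$ and $N_1$ be the first two groups, and let $N_0$ be the coordinates of modulus at most $T$ in the third. The atoms and weights of $\nu_1^{(n)}$ and $\nu_2^{(n)}$ converge to those of $\nu_1$ and $\nu_2$. Hence the functions $L_i$, $L_i^*$ and $p_\nu$ of the profiles converge locally uniformly. With the bound (12) of Appendix B, this gives $F(\nu^{(n)})\to F(\nu)$.

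By Lemma 1, $F_n\to F(\nu)$ uniformly on our set. Equations (5) and (6) complete the proof. ∎

### C. From Near Singularity to Eigenvalues

We prove Theorem 4. With the decomposition (2), put
$$f(\zeta)=\det\big(\mathrm{Id}-(\zeta-Y')^{-1}B\big)=\frac{\det(\zeta-X)}{\det(\zeta-Y')}.$$
This function is holomorphic on the connected domain $\{|\zeta|>r_0\}\cup\{\infty\}$, and $f(\infty)=1$. Its zeros are eigenvalues of $X$.

The matrix inside the first determinant has norm at most $1+2\kappa A$, and at most $k$ of its singular values exceed one. So $|f|\le M:=(1+2\kappa A)^k$. At $\zeta=z$ this matrix equals $(z-Y')^{-1}(z-X)$, whose smallest singular value is at most $2\kappa s_1$. So $|f(z)|\le2\kappa Ms_1$.

If the theorem failed, there would be a sequence of such functions with $f(z)\to0$ and no zero within $\eta$ of $z$. By Montel's theorem, a subsequence converges locally uniformly. The limit vanishes at $z$ and equals one at infinity. This contradicts Hurwitz's theorem. ∎

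## V. Examples

*Random signs.* Since $\cosh t\le e^{t^2/2}$, we have $\sigma=1$. By Theorem 1 and Corollary 1, for every $r>1$,
$$\lim_{n\to\infty}\frac1n\log\Pr(\rho(X)\ge r)=\lim_{n\to\infty}\frac1n\log\Pr\big(\max_a\mathrm{Re}\,\lambda_a(X)\ge r\big)=-\frac{r^2-1-2\log r}2 .$$
For entries uniform on the unit circle, $\sigma=1$ again, and the exponent is twice as large.

*Sparse interactions.* Let $\xi=\pm p^{-1/2}$ with probability $p/2$ each, and $\xi=0$ otherwise. Its even moments are $\mathrm E\xi^{2\ell}=p^{1-\ell}$. For $p\ge1/3$ they are at most the Gaussian moments $(2\ell-1)!!$, so $\sigma=1$. For $p<1/3$ the fourth moment exceeds three, so $\sigma>1$. The rate is therefore Gaussian at all radii exactly when $p\ge1/3$. For smaller $p$ it is Gaussian near $r=1$ and strictly smaller for large $r$.

*Skewed entries.* A real $\xi$ with $\mathrm E\xi^3\ne0$ has $\sigma>1$, so its rate is not Gaussian for large $r$.

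## VI. Conclusion

We have established large deviation principles outside the unit disk for the eigenvalues and the spectral radius of i.i.d. matrices under (H), which covers all bounded entry distributions. For real entries and for entries with $\mathrm E\xi^2=0$, we have also characterized when the rate is the Gaussian one. The method compares the volume of vectors matching a quadratic form, computed for a fixed spectrum, with the average of that volume.

## Appendix A. Properties of Rate Functions

We first record a fact about $2\times2$ real covariance matrices. Let $|z|>1$, and let $W$ be centered and independent of $\xi$. The covariance of $\xi W/z$ is a linear function $\mathcal T_z$ of the covariance of $W$. This map preserves positive semidefiniteness and multiplies the trace by $|z|^{-2}$. So for each covariance $\Gamma_0$, the equation
$$\Gamma=\mathcal T_z\Gamma+\Gamma_0\tag{9}$$
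has the positive semidefinite solution $\sum_{\ell\ge0}\mathcal T_z^\ell\Gamma_0$.

**Proposition 3.** *Let $|z|=r>1$.*

1. *$I(z)\le\varphi(r^2)$.*
2. *We have*
$$I(z)\ge\frac\beta2\min_{0\le\alpha\le1}\Big[\varphi\Big(\frac{r^2(1-\alpha)}{1+(\sigma^2-1)\alpha}\Big)+\frac{\alpha r^2}{\sigma^2}\Big]>0 .$$
3. *$I(\theta z)\le\theta^2I(z)$ for $1/r<\theta<1$.*

*Proof.* 1) Take $\nu=(\mathcal{CN}(0,b),0,0)$. Then $S_\nu\sim\mathcal{CN}(0,1+b)$, and $\mathcal I_z(\nu)\to\varphi(r^2)$ as $b\to\infty$.

2) Given a profile, let $b=\int|x|^2d\nu_0$, $a=m(\nu)-b$ and $V=1+b+\sigma^2a$. Since $\Lambda\le\sigma^2\Lambda_0$, the function $L_0$ is at most the logarithmic moment generating function of a centered Gaussian $G$ with $\mathrm E|G|^2=V$. If $\beta=2$, then $G$ is circularly symmetric.

For $\lambda\ge0$, the function $e^{\lambda|s|^2}$ is a Gaussian mixture of the functions $e^{\mathrm{Re}(ts)}$. Hence, for $0\le\lambda<\beta/(2V)$,
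$$\mathrm Ee^{\lambda|S_\nu|^2}\le\mathrm Ee^{\lambda|G|^2}\le(1-2\lambda V/\beta)^{-\beta/2}.$$
The entropy inequality $D(q\|p)\ge\int f\,dq-\log\int e^f dp$, optimized over $f=\lambda|s|^2$, gives
$$D(z\nu_0\|p_\nu)\ge\tfrac\beta2\varphi(r^2b/V).$$

Next, $\Lambda_0(t)\le|t|^2/(2\beta)$, so $L_1$ and $L_2$ are at most $(1+\sigma^2(a+b))|t|^2/(2\beta)$. Taking Legendre transforms,
$$\mathcal I_z(\nu)\ge\frac\beta2\Big[\varphi\Big(\frac{r^2b}{1+b+\sigma^2a}\Big)+\frac{r^2a}{1+\sigma^2(a+b)}\Big].$$
Put $\alpha=a/(a+b)$ and let $a+b\to\infty$; the convergence is uniform in $\alpha$. The resulting function of $\alpha$ is continuous and strictly positive on $[0,1]$.

3) Put $z'=\theta z$. Given a profile $\nu$, take independent $U\sim\nu_0$, $S\sim p_\nu$ and a centered Gaussian $W$. By (9), we may choose the covariance $\Gamma$ of $W$ so that
$$\Gamma=\mathcal T_{z'}\Gamma+(1-\theta^2)\mathcal T_{z'}\mathrm{Cov}(S).$$
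Define a new profile $\nu'$. Let $\nu_2'=\nu_2$, let $\nu_1'$ be $\theta$ times the image of $\nu_1$ under $x\mapsto\theta^{-1/2}x$, and let
$$\nu_0'=\theta^2\,\mathrm{law}\Big(\frac{zU+W}{z'}\Big)+(1-\theta^2)\,\mathrm{law}\Big(\frac{S+W}{z'}\Big).$$
Then $m(\nu')\ge m(\nu)$. The measures $\nu_1'$ and $\nu_1$ have the same second moments, and the choice of $\Gamma$ gives
$$\int\Lambda_0(tx)\,d\nu_0'=\int\Lambda_0(tx)\,d\nu_0+\tfrac12\mathrm E(\mathrm{Re}(tW))^2 .$$
So $S_{\nu'}$ has the law of $S+W$. Convexity and data processing give
$$D(z'\nu_0'\|p_{\nu'})\le\theta^2D(z\nu_0\|p_\nu).$$

For $i=1,2$, homogeneity, Jensen's inequality over $W$, and $\Lambda\ge0$ show that $L_i'(t)\ge\theta^iL_i(\theta^{-i/2}t)$. Hence $(L_i')^*(s)\le\theta^iL_i^*(\theta^{-i/2}s)$. In both cases,
$$\int(L_i')^*(z'x)\,d\nu_i'\le\theta^2\int L_i^*(zx)\,d\nu_i .$$
Thus $\mathcal I_{z'}(\nu')\le\theta^2\mathcal I_z(\nu)$, which proves the claim. ∎

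## Appendix B. Large Deviation Estimates

### 1) Proof of Proposition 2

We use the weighted Pinsker inequality of Bolley and Villani [15] in the following form. If $\int e^{c|x|^2}d\mu<\infty$ for some $c>0$, then every probability measure $q$ satisfies
$$\int(1+|x|^2)\,d|q-\mu|\le C_\mu\Big(\sqrt{D(q\|\mu)}+D(q\|\mu)\Big).$$

Let $K\ge1$, and let $\mathcal E$ be a set of matrices with probability at least $e^{-Kn}$. We show that, for large $n$, $\mathcal E$ contains a matrix within $\|\cdot\|_4$-distance $C\sqrt K$ of $\mathcal G_n$, where $C$ depends only on $\mu$. The proposition follows by taking $\mathcal E$ to be the set of matrices that are not $C\sqrt K$-regular.

*The coupling.* Index the $n^2$ positions by $a$. Generate, one at a time, the unnormalized entries $\xi_a'$ of a matrix $X'$ with the law of $X$ conditioned on $\mathcal E$. Let $q_a$ be the law of $\xi_a'$ given the earlier entries, and put $k_a=D(q_a\|\mu)$. The chain rule gives
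$$\mathrm E\sum_ak_a\le Kn .$$
At each step, also draw $\xi_a\sim\mu$, maximally coupled with $\xi_a'$. The $\xi_a$ are i.i.d. and define a normalized matrix $Y$. Write $d_a=\xi_a'-\xi_a$, and let $\mathrm E_a$ be expectation given the earlier steps. On $\{d_a\neq0\}$ the two variables have the sub-probability laws $(q_a-\mu)^+$ and $(\mu-q_a)^+$. Hence
$$\mathrm E_a\big[|d_a|+|d_a|^2\big]\le C(\sqrt{k_a}+k_a).\tag{10}$$
We split $d_a=e_a+f_a$, where
$$d_a'=d_a\mathbf 1\{k_a\le1,\ |d_a|\le n^{1/4}\},\qquad e_a=d_a'-\mathrm E_ad_a',\qquad f_a=(d_a-d_a')+\mathrm E_ad_a' .$$

*The matrix $f$.* By (10), $|\mathrm E_ad_a'|^2\le Ck_a$. We also have
$$\mathrm E_a|d_a-d_a'|^2\le C(k_a+1/n).$$
For $k_a>1$ this is (10). For $k_a\le1$, put $\psi(x)=|x|^2\mathbf 1\{|x|>n^{1/4}/2\}$, so that $|d_a-d_a'|^2\le4\psi(\xi_a')+4\psi(\xi_a)$. Then $\int\psi\,d\mu\le C/n$, and for small $c>0$ the entropy inequality gives
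$$c\int\psi\,dq_a\le k_a+\log\int e^{c\psi}d\mu\le k_a+C/n .$$
Summing over $a$, we obtain $\mathrm E\|f\|_4^2\le\mathrm E\|f\|_2^2\le CKn$.

*The matrix $e$.* The $e_a$ are martingale differences with $|e_a|\le2n^{1/4}$ and $\mathrm E_a|e_a|^2\le C\sqrt{k_a}$. Expand $\|e\|_4^4=\mathrm{tr}(ee^\dagger)^2$. Every term involving four distinct positions has mean zero, and each other term lies in a single row or column. So, with $\ell$ ranging over all rows and columns,
$$\begin{aligned}\mathrm E\|e\|_4^4&\le\sum_\ell\mathrm E\Big(\sum_{a\in\ell}|e_a|^2\Big)^2
\le2\sum_\ell\Big[\mathrm E\Big(\sum_{a\in\ell}\mathrm E_a|e_a|^2\Big)^2+\sum_{a\in\ell}\mathrm E|e_a|^4\Big]\\
&\le Cn\sum_a\mathrm Ek_a+C\sqrt n\sum_a\mathrm E\sqrt{k_a}\le CKn^2 .\end{aligned}$$
The second inequality uses the orthogonality of the differences $|e_a|^2-\mathrm E_a|e_a|^2$. The last two use the Cauchy–Schwarz inequality.

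*Conclusion.* Since $X'-Y=(e+f)/\sqrt n$, we have $\mathrm E\|X'-Y\|_4\le C\sqrt K$. Thus $\|X'-Y\|_4\le3C\sqrt K$ with probability at least $2/3$. Also $X'\in\mathcal E$ almost surely, and $Y\in\mathcal G_n$ with probability tending to one. For large $n$, some outcome has all three properties. ∎

### 2) Proof of Lemma 1

*The density $p_v$.* Let $L_v(t)=|t|^2/4+\sum_b\Lambda(tv_b)$ be the logarithmic moment generating function of $p_v$. If a continuous function $L$ satisfies $L(0)=0$ and $L(t)\ge|t|^2/4$, then $0\le L^*(s)\le|s|^2$, and the supremum defining $L^*(s)$ is attained in $|t|\le4|s|$. This applies to $L_v$ and to each $L_i$.

Fix $s$, and tilt the variables $\xi_b$ and $g$ exponentially by the maximizer for $L_v^*(s)$. Under the tilted law, the sum has the form $U+g'$ with $g'\sim\mathcal{CN}(0,1)$ independent of $U$. The variable $U$ has mean $s$, and its variance is at most $C|v|^2$ by (H). Thus
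$$p_v(s)=e^{-L_v^*(s)}\,\pi^{-1}\,\tilde{\mathrm E}\,e^{-|s-U|^2}.$$
By Jensen's inequality, the expectation lies in $[e^{-C|v|^2},1]$. Therefore
$$|-\log p_v(s)-L_v^*(s)|\le C\qquad\text{for all }s\in\mathbb C,\ |v|^2\le4R .\tag{11}$$
The same use of Jensen's inequality without tilting gives
$$0\le-\log p_v(s)\le|s|^2+|v|^2+\log\pi,\qquad 0\le-\log p_\nu(s)\le|s|^2+m(\nu)+\log\pi .\tag{12}$$

Now take a separated sequence. By (c), only $o(n)$ indices lie outside $N_0$. By (b) and (12), the rows outside $N_0\cup N_1\cup N_2$ contribute $o(1)$ to $F_n$.

*Rows in $N_1$ and $N_2$.* Let $a\in N_i$ with $i\in\{1,2\}$, and let $|t|\le4|z||y_a|$. For $b\in N_j$ put $u=|y_a||v_b|$, so that $|tv_b|\le4|z|u$. By (a), $u\le1/T$ if $i+j<2$, and $u\ge T$ if $i+j>2$. Hence (1) gives, uniformly,
$$|\Lambda(tv_b)-\Lambda_{ij}(tv_b)|\le o(1)\,|y_a|^2|v_b|^2 .$$
By (b), the remaining columns contribute $o(1)|y_a|^2$ to $L_v(t)$. By homogeneity, or trivially when $i+j=2$,
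$$\sum_{b\in N_j}\Lambda_{ij}(tv_b)=n^{i/2}\int\Lambda_{ij}(n^{-i/4}tx)\,d\nu_j^{(n)}(x).$$

For $j=0$, replacing $\nu_0^{(n)}$ by $\nu_0$ changes this expression by $o(1)|t|^2$. Indeed, $\nu_0^{(n)}$, with its missing mass placed at zero, converges to $\nu_0$ in the quadratic Wasserstein distance, and the gradients of $\Lambda$ and $\Lambda_0$ are bounded by $C|\cdot|$.

So, with $L_i$ computed from the profile $\nu^{(n)}$,
$$\big|L_v(t)-n^{i/2}L_i(n^{-i/4}t)\big|\le o(1)|y_a|^2\qquad\text{for }|t|\le4|z||y_a| .$$
Both Legendre transforms at $zy_a$ are attained in this disk. It follows that
$$L_v^*(zy_a)=n^{i/2}L_i^*(zn^{-i/4}y_a)+o(1)|y_a|^2 .$$
Sum over $a\in N_i$, and use (11) and $|N_i|=o(n)$. These rows contribute $\int L_i^*(zx)\,d\nu_i^{(n)}+o(1)$ to $F_n$.

*Rows in $N_0$.* We have $p_v(s)=\pi^{-1}\mathrm E\exp(-|s-\sum_b\xi_bv_b|^2)$, and the function $e^{-|x|^2}$ has bounded derivatives of every order. For each $b\notin N_2$, replace $\xi_b$ by a Gaussian variable with the same covariance. By Lindeberg's argument, the error is at most $C\sum_{b\notin N_2}|v_b|^3$, which is $o(1)$ by (a) and (b). By (b) and (c), the covariance of the resulting Gaussian part is within $o(1)$ of the one in $S_{\nu^{(n)}}$. Hence $p_v-p_{\nu^{(n)}}\to0$ uniformly.

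By (12), the logarithms of these two densities differ by $o(1)$ on bounded sets. They are also equicontinuous there, and they grow at most quadratically. Condition (c) now shows that the rows in $N_0$ contribute
$$-\int\log p_{\nu^{(n)}}(zx)\,d\nu_0(x)+o(1).$$
Adding the three contributions proves the lemma. ∎

## Appendix C. Proof of Corollary 1

*The Gaussian upper bound.* We show that $I(r)\le\frac\beta2\varphi(r^2)$. For $\beta=2$ this is Proposition 3(1). For real $\xi$, take $\nu_1=\nu_2=0$. Let $\nu_0$ be centered Gaussian, with independent real and imaginary parts of variances $b$ and $b'=1/(2(r^2-1))$. The real and imaginary parts of $S_\nu$ are then independent, with variances $b+\frac12$ and $b'+\frac12=r^2b'$. Only the real part contributes to the relative entropy, which tends to $\frac12\varphi(r^2)$ as $b\to\infty$.

*Part 1.* In Proposition 3(2), the argument of $\varphi$ is at least $r^2(1-\sigma^2\alpha)$. The function $\varphi$ is convex and nondecreasing, with $\varphi'(r^2)=1-r^{-2}$. So the bracket is at least
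$$\varphi(r^2)+\alpha r^2\big[\sigma^{-2}-\sigma^2(1-r^{-2})\big].$$
This is at least $\varphi(r^2)$ when $r^{-2}\ge1-\sigma^{-4}$, which matches the upper bound.

*Part 2.* The argument of $\varphi$ in Proposition 3(2) is also at least $r^2(1-\alpha)/\sigma^2$. Since $\varphi'\le1$, the bracket is at least $\varphi(r^2/\sigma^2)$. This proves the lower bound.

It remains to show that $J(r)\le\beta r^2/(2\sigma^2)$. Fix $0<\tau<\sigma$. The inequality $\Lambda\le\tau^2\Lambda_0$ fails, so by Legendre duality there is a $w\ne0$ with
$$\Lambda^*(w)<\frac{\beta|w|^2}{2\tau^2}.$$
(For real $\xi$, both $\Lambda^*$ and $\Lambda_0^*$ are infinite off the real axis.)

Put $c=r/|w|$ and $z=cw$. For $x>0$ take $\nu_1=c\,\delta_x$ and $\nu_2=0$. Let $\nu_0$ be the law of $W/z$, where $W$ is centered Gaussian and its covariance solves (9) with $\Gamma_0=\mathrm{Cov}(g+\sqrt c\,x\xi)$. Then $S_\nu$ has the law of $W$, so the relative entropy term vanishes. Since $L_1(t)\ge c\Lambda(tx)$,
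$$\mathcal I_z(\nu)=c\,L_1^*(zx)\le c^2\Lambda^*(w)<\frac{\beta r^2}{2\tau^2}.$$
Let $x\to\infty$, which sends the mass to infinity, and then let $\tau\uparrow\sigma$.

*Part 3.* If $\sigma=1$, Part 1 covers every $r>1$. If $\sigma>1$, then $r^2/\sigma^2<\varphi(r^2)$ for large $r$, and Part 2 applies. ∎
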